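\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\wn}[2]{[\![#1]\!]_{#2}}
\newcommand{\Vb}{\bar V}
\newcommand{\Va}{V^{\mathrm{app}}}

\begin{document}

\title[Stochastic Hall--MHD: global smooth solutions]{Stochastic resistive Hall--MHD with arbitrarily small current fluctuations: global smooth solutions via iterated homogenisation}
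\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional viscous and resistive Hall--magnetohydrodynamic (Hall--MHD) system on the torus, with a Stratonovich noise that enters Ohm's law as a current fluctuation and that transports and stretches the magnetic field and the vorticity. We prove that a noise of this form can prevent blow-up. Given any ball of initial data in $H^3$ and any $\eps>0$, we construct $24$ smooth, solenoidal, time-dependent noise coefficients for which each strong solution starting in the ball is global with probability at least $1-\eps$. The coefficients can be taken arbitrarily small in $C^\gamma$, $\gamma<\frac12$, and supported in an arbitrarily short time interval. The proof rests on a mean-field theorem: along a suitable vanishing sequence of noises, the solutions converge, uniformly in space and time, to those of Hall--MHD with an arbitrarily large additional resistivity and viscosity. The exponent $\frac12$ in this theorem is sharp. The results also hold for electron MHD.
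\end{abstract}
\maketitle

\section{Introduction}

The equations of magnetohydrodynamics (MHD) govern a conducting fluid together with the magnetic field that it carries. When the field varies over distances shorter than the ion skin depth, it follows the electrons rather than the bulk of the fluid, and Ohm's law acquires the Hall term. The resulting Hall--MHD system is a basic model of fast magnetic reconnection. The Hall term contains as many derivatives as the resistive term. The induction equation is therefore quasilinear, and its natural scaling leaves the amplitude of the field unchanged. No global regularity theorem for large data is available, even when the fluid is held at rest.

Unresolved motions and currents are often represented by noise. They have long been expected to act on large scales as an additional, turbulent, resistivity~\cite{KraRad80}, and it is a long-standing question whether noise improves the well-posedness of three-dimensional fluid models~\cite{FlaLuo21}. We establish both effects for Hall--MHD.

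\subsection{Problem introduction}

On the torus $\T=(\R/2\pi\mathbb Z)^3$ we study the system
\begin{subequations}\label{equ:shmhd}
\begin{align}
&\dd\omega-\big[\nu\Delta\omega+\curl(u\times\omega+J\times B)\big]\dd t=\sum_i\curl(\chi_i\times\omega)\circ\dd\beta_i,\label{equ:shmhd w}\\
&\dd B+\curl E\,\dd t=\sum_i\curl(\chi_i\times B+\mu\chi_i)\circ\dd\beta_i,\label{equ:shmhd B}\\
&E=\sigma J+\eta J\times B-u\times B,\qquad J=\curl B,\qquad \omega=\curl u,\\
&\divg u=\divg B=0,\qquad \textstyle\int_{\T}u\,\dd x=0,\qquad (u,B)(0)=(u_0,B_0).
\end{align}
\end{subequations}
The unknowns are the velocity $u$ and the magnetic field $B$. The viscosity $\nu$, the resistivity $\sigma$ and the Hall coefficient $\eta$ are positive constants, and $\mu\in\R$. The $\beta_i$ are independent real Brownian motions, and the $\chi_i(t,x)$ are prescribed solenoidal fields.

Replacing $\chi_i$ by $-\eta\chi_i$ and taking $\mu=\sigma/\eta$ turns the noise in \eqref{equ:shmhd B} into $-\curl(\sigma\chi_i+\eta\chi_i\times B)$. This is the current noise of Soenjaya~\cite{Soe26}, read in the Stratonovich sense. For $\mu=0$, both $\omega$ and $B$ are frozen into the random velocity $\sum_i\chi_i\dot\beta_i$, as in Holm's stochastic advection by Lie transport~\cite{Hol15}. Setting $u=0$ and deleting \eqref{equ:shmhd w} gives \emph{stochastic electron MHD}, in which the current noise is the only noise.

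Given a function $K(t)\ge0$, we call \emph{$K$-system} the deterministic system obtained from \eqref{equ:shmhd} by removing the noise and replacing $(\nu,\sigma)$ with $(\nu+K(t),\sigma+K(t))$.

\subsection{Literature review}

For \emph{deterministic} Hall--MHD, global weak solutions were constructed in~\cite{AchDegFroLiu11}. Smooth solutions exist locally in time, and globally for small data~\cite{ChaDegLiu14,DanTan22}. We refer to~\cite{Dai21} for non-uniqueness of weak solutions with Leray--Hopf regularity, and to~\cite{JunShi26} for recent work on eventual regularity.

In the \emph{stochastic} case, martingale solutions were obtained in~\cite{Yam17,Mot23}, and a relaxed electron MHD model with random diffusion was studied in~\cite{HuPenYan25}. Our starting point is~\cite{Soe26}, which introduced the current noise and constructed martingale solutions in convex polyhedra as limits of a finite element scheme. Since uniqueness is unknown, the scheme is shown to converge only along subsequences. This raises the question of whether current noise can give global solutions that are smooth and unique.

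Regularisation by transport noise in three dimensions began with Flandoli and Luo~\cite{FlaLuo21}, who used the scaling limit of Galeati~\cite{Gal20} to prevent blow-up in the Navier--Stokes equations with high probability. Their noise transports the vorticity without stretching it, and they explain why stretching defeats their estimates. A related result for MHD without the Hall term is in~\cite{Luo23}. Agresti~\cite{Agr26} treated transport noise in the velocity formulation. Agresti, Butori and Luongo~\cite{AgrButLuo26} included stretching, for logarithmically hyperdissipative Navier--Stokes equations. For the linear induction equation, Butori and Luongo~\cite{ButLuo24} derived an $\alpha$-effect and an eddy resistivity, the latter bounded by a multiple of the molecular resistivity.

The fluid equations in these works are semilinear, and the results on blow-up use a strong noise at high frequency. Heuristically, a stretching noise of intensity $\kappa$ creates magnetic fluctuations of size $(\kappa/\sigma)^{1/2}|B|$, however high its frequency. The Hall term does not become negligible on such fluctuations, since at every scale its ratio to the resistive term is $\eta/\sigma$ times the amplitude of the field. A different mechanism is needed. We know of no earlier result in which noise prevents blow-up for Hall--MHD or electron MHD with large data.

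\subsection{Contributions of this paper}

We prove two main results. Theorem~\ref{the:eddy} states that smooth solutions of the $K$-system, with $K$ as large as we please, are limits in probability of solutions of \eqref{equ:shmhd} whose noise tends to zero in $C^\gamma$, $\gamma<\frac12$. The convergence is uniform in space and time. For $\gamma>\frac12$ this is impossible, by Proposition~\ref{prop:sharp}. Theorem~\ref{the:global} states that, for any ball of data in $H^3$, one such noise, acting for an arbitrarily short time, makes the solution global and smooth with probability arbitrarily close to one. If the noise may be restarted, the probability is one (Corollary~\ref{cor:as}).

The proof uses stretching to produce a large resistivity while keeping the fluctuations of $B$ uniformly small. It has three stages, listed from the finest scale to the coarsest.
\begin{enumerate}
\item A helical noise of frequency $N$ and amplitude $N^{-1/2}$ produces, through its It\^o correction, a term $\curl(\alpha B)$. Here $\alpha(t,x)$ is any prescribed symmetric matrix field.
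\item A travelling wave in the scalar part of $\alpha$ produces a drift. Hence non-symmetric fields $\alpha$ can be reached as well.
\item For the non-symmetric choice $\alpha B=-(f\cdot B)\nabla\phi$, with $f$ a fixed vector, $\curl(\alpha B)$ vanishes on constant fields. A rapidly oscillating $\phi$ then raises the resistivity slightly, with fluctuations that tend to zero. We iterate this step over many scales. The Hall term distorts the gain, and we make the distortion small by applying $\phi$ in short pulses.
\end{enumerate}
The $\alpha$-effect is classical~\cite{KraRad80}, and it was derived from white noise in~\cite{ButLuo24}. That fluctuations of $\alpha$ change the effective resistivity was observed by Kraichnan~\cite{Kra76}. Building a large diffusivity over many scales is the idea of reiterated homogenisation~\cite{BenLioPap78,ArmVic25}, and generating new terms by fast oscillations is familiar from control theory~\cite{AgrSar05}.

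The results have the following limitations. The noise depends on time and on the size of the data, and its frequencies are not quantified. Unlike~\cite{Soe26}, we work on the torus, with Stratonovich integrals and with transport noise in the momentum equation. Uniqueness is asserted among strong solutions.

Section~\ref{sec:prelim} fixes the notation and the notion of solution. Section~\ref{sec:det} carries out the two deterministic stages. Section~\ref{sec:conv} treats the stochastic stage and proves the main theorems. The appendices contain auxiliary inequalities and the parabolic theory that we use.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We fix $p=40$, $\vartheta=\frac1{32}$ and $m=\min\{\nu,\sigma\}$. The norms of $L^p(\T)$, $L^\infty(\T)$ and the Bessel potential space $H^{s,p}(\T)$ are $\norm{\cdot}{p}$, $\norm{\cdot}{\infty}$ and $\norm{\cdot}{s,p}$. For $t>0$ we set
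\[
\mathcal C_t:=C^\vartheta([0,t]\times\T),\qquad
\mathbb X^s_t:=L^p(0,t;H^{s,p})\cap W^{1,p}(0,t;H^{s-2,p}).
\]
The vectors $e_1,e_2,e_3$ form the standard basis of $\R^3$.

We write $V=(\omega,B)\in\R^3\times\R^3$. Operations of vector calculus, and $3\times3$ matrices, act on each of the two blocks. For example, $\chi\times V=(\chi\times\omega,\chi\times B)$ and $V_f:=f\cdot V=(f\cdot\omega,f\cdot B)$. Let $D(\omega,B):=(\nu\omega,\sigma B)$, let $\mathcal K:=\curl(-\Delta)^{-1}$ be the Biot--Savart operator, and put
\[
a_0(V)\nabla V':=\big((\curl B')\times B,\,-\eta(\curl B')\times B\big),\qquad F(V):=(\mathcal K\omega)\times V.
\]
Thus $a_0(V)$ is a linear map from $\R^{6\times3}$ to $\R^6$. With $G_iV:=\curl(\chi_i\times V+(0,\mu\chi_i))$, the It\^o form of \eqref{equ:shmhd} is
\begin{equation}\label{equ:ito}
\dd V=\Big[D\Delta V+\curl\Big(a_0(V)\nabla V+F(V)+\frac12\sum_i\chi_i\times G_iV\Big)\Big]\dd t+\sum_iG_iV\,\dd\beta_i.
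\end{equation}

To a linear map $a:\R^{6\times3}\to\R^6$ we associate the matrices $A^{jk}z:=\delta_{jk}Dz+e_j\times a(z\otimes e_k)$, so that $D\Delta v+\curl(a\nabla v)=\partial_j(A^{jk}\partial_kv)$. Its \emph{symbol} is $A(a;\xi):=\xi_j\xi_kA^{jk}$. We also write $\curl$ for the linear map $\nabla V\mapsto\curl V$. For $|\xi|=1$, $\kappa\ge0$ and $\Pi=\mathrm{Id}-\xi\otimes\xi$, a direct computation gives
\begin{equation}\label{equ:symbol}
A(a_0(V)-\kappa\curl;\xi)=\begin{pmatrix}\nu+\kappa\Pi&(\xi\cdot B)\,\xi\times\\0&\sigma+\kappa\Pi-\eta(\xi\cdot B)\,\xi\times\end{pmatrix}.
\end{equation}
Since $\xi\times$ is skew-symmetric, all eigenvalues of this matrix have real part at least $m$.

All proofs below apply to electron MHD once the first block and the term $F$ are deleted.

\subsection{Assumptions on the data and the noise}

The Brownian motions are defined on a given stochastic basis satisfying the usual conditions. An \emph{admissible datum} is a deterministic pair $(u_0,B_0)$ of solenoidal fields in $H^3(\T)$ such that $u_0$ has zero mean. The mean $B^\flat$ of $B_0$ is arbitrary, and it is conserved. A \emph{noise} is a finite family $\chi=(\chi_i)$ of deterministic solenoidal fields in $C_c^\infty((0,\infty)\times\T;\R^3)$. We measure its size by
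\[
|\chi|_\gamma:=\Big(\sum_i\sup_{t>0}\norm{\chi_i(t)}{C^\gamma(\T)}^2\Big)^{1/2},\qquad 0<\gamma<1.
\]

\subsection{Strong solution}

\begin{definition}
A \emph{strong solution} of \eqref{equ:shmhd} consists of a stopping time $\tau>0$ and an adapted process $(u,B)$ with paths in $C([0,\tau);H^3)\cap C((0,\tau);C^\infty)$, such that the constraints and the initial condition hold and $V=(\curl u,B)$ satisfies \eqref{equ:ito} on $[0,\tau)$. It is \emph{maximal} if every strong solution is a restriction of it.
\end{definition}

\begin{proposition}\label{prop:local}
For every noise and every admissible datum, a maximal strong solution exists. In particular, strong solutions are pathwise unique. Almost surely on $\{\tau<\infty\}$, the field $V$ does not belong to $C^\vartheta([t,\tau)\times\T)$ for any $t<\tau$.
\end{proposition}

\begin{proof}
The noise vanishes near $t=0$. There the energy method of~\cite{ChaDegLiu14} (see \eqref{equ:energy} below) gives a local solution in $C([0,t_1];H^3)$. By Lemma~\ref{lem:quasilinear}, it is unique, and smooth for $t>0$.

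The equation $\dd\Phi=\sum_i\chi_i(t,\Phi)\circ\dd\beta_i$, $\Phi_0=\mathrm{id}$, generates a flow of smooth volume-preserving diffeomorphisms, which is H\"older continuous in time with values in every $C^k$; see~\cite[Chapter~4]{Kun90}. Put $\Phi^*v:=(\nabla\Phi)^{-1}v\circ\Phi$. For solenoidal $v$ we have $\curl(\chi_i\times v)=v\cdot\nabla\chi_i-\chi_i\cdot\nabla v$. By the It\^o--Wentzell formula~\cite[Section~3.3]{Kun90}, $V$ therefore solves \eqref{equ:ito} if and only if
\[
\widetilde V:=\Phi^*V-\sum_i\int_0^t\Phi^*(0,\mu\curl\chi_i)\circ\dd\beta_i
\]
solves the random equation
\[
\partial_t\widetilde V=\Phi^*\big[D\Delta V+\curl(a_0(V)\nabla V+F(V))\big].
\]
For almost every path this equation has the form \eqref{equ:general}. Its principal symbol is similar to $A(a_0(V\circ\Phi);(\nabla\Phi)^{-\top}\xi)$, so it is elliptic by \eqref{equ:symbol}. Lemma~\ref{lem:quasilinear} gives a unique maximal solution, together with the continuation criterion. This solution is adapted, being constructed by Picard iteration from the past of the coefficients. It is solenoidal, because each block of $\divg\widetilde V$ solves a linear parabolic equation with zero data.
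\end{proof}

\section{Mean-field approximation}\label{sec:det}

\subsection{Mean-field setup}\label{subsec:setup}

Throughout this section we fix $T>0$, an open interval $I$ with closure in $(0,T)$, and
\[
K(t)=K_0\,\zeta(t)^2,\qquad K_0>0,\quad\zeta\in C_c^\infty(I),\quad|\zeta|\le1.
\]
We also fix a family $\mathcal V$ of solutions $V=(\omega,B)$ of the $K$-system that is bounded in $C^\infty([0,T]\times\T)$. Let $\mathcal V_0$ be the set of their initial values, let $R_1:=\sup_{V\in\mathcal V}\sup|V|$, and let $\mathcal O\subset\R^6$ be the closed ball of radius $R_1+2$ centred at the origin.

By \eqref{equ:symbol} and compactness, there is $\eps_*>0$ with the following property. If $\mathfrak A$ is the closed $\eps_*$-neighbourhood of
\[
\{a_0(V)-\kappa\curl:\ V\in\mathcal O,\ 0\le\kappa\le K_0\},
\]
then the eigenvalues of $A(a;\xi)$ have real part at least $m/2$ for all $a\in\mathfrak A$ and $|\xi|=1$. Hence Lemma~\ref{lem:linear}(i), with exponent $p$, holds with \emph{one constant $C_0$ for all continuous coefficients with values in $\mathfrak A$}.

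A \emph{mean-field system} $(a,b)$ is an equation
\begin{equation}\label{equ:mf}
\partial_tV=D\Delta V+\curl\big(a(t,V)\nabla V+b(t,x,V)+F(V)\big),
\end{equation}
where $a:[0,T]\times\mathcal O\to\mathfrak A$ and $b:[0,T]\times\T\times\mathcal O\to\R^6$ are smooth, and where $a=a_0$ and $b=0$ for $t$ outside a compact subset of $I$. If $b=\alpha(t,x)V$ with a $3\times3$ matrix field $\alpha$, we denote the system by $(a,\alpha)$. The equation makes sense for all $\R^6$-valued fields, and it preserves the constraint $\divg V=0$. The $K$-system is $(\bar a,0)$, where $\bar a:=a_0-K\curl$.

We call $(a,b)$ \emph{regular} if its solutions with data in $\mathcal V_0$ exist on $[0,T]$, are bounded in $\mathcal C_T$, and take values in a common ball of radius less than $R_1+1$ centred at the origin. They are then bounded in $C^\infty([0,T]\times\T)$. Indeed, they coincide with the elements of $\mathcal V$ until time $\inf I$, and Lemma~\ref{lem:quasilinear} applies afterwards. The \emph{distance} between two regular systems is the supremum over $\mathcal V_0$ of the $\mathcal C_T$-distance between their solutions. A sequence of systems \emph{approximates} a regular system if its members are eventually regular and their distance to it tends to zero.

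We shall use the following continuity argument. Let $\Vb$ and $V$ solve, with the same datum in $\mathcal V_0$, a regular system and the $n$th member of a sequence. Suppose that there are $\eps_0>0$ and $o_n\to0$, independent of the datum, such that
\begin{equation}\label{equ:bootstrap}
V\text{ exists on }[0,t]\text{ and }|V-\Vb|\le\eps_0\text{ there}\quad\Longrightarrow\quad\norm{V-\Vb}{\mathcal C_t}\le o_n.
\end{equation}
Then, for large $n$, the threshold $\eps_0$ is never reached, and Lemma~\ref{lem:quasilinear} continues $V$ to $[0,T]$. So the sequence approximates the regular system.

\subsection{Stability estimates}

In this subsection $\Vb$ ranges over a bounded subset of $C^\infty([0,T]\times\T)$, with values in $\mathcal O$. Constants may depend on this set and on the system, but not on $t\le T$. We omit the arguments $t,x$ of $a$ and $b$. Note that $\curl X=\divg g$ for a matrix field $g$ with $|g|=\sqrt2|X|$.

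\begin{lemma}\label{lem:stab1}
Let $r\in\mathbb X^1_t$ satisfy $r(0)=0$ and $\partial_tr-D\Delta r-\curl(a(\Vb)\nabla r)=\divg g_1+g_0$. Suppose that, at each time,
\[
\norm{g_1}{p}\le\frac1{2C_0}\norm{\nabla r}{p}+C_1\norm{r}{p}+\eps,\qquad\norm{g_0}{p}\le\eps.
\]
Then $\norm{r}{\mathcal C_t}\le C\eps$, where $C$ may depend on $C_1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:linear}(i) with $\lambda\ge\lambda_0$ and $\lambda^{1/2}\ge2C_0C_1+1$. The terms containing $r$ are absorbed, so $\norm{r}{L^p(0,t;H^{1,p})}\le C\eps$. The equation then gives $\norm{r}{\mathbb X^1_t}\le C\eps$, and we conclude by Lemma~\ref{lem:embedding}.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $(a,b)$ be regular. If $(a',b')$ is a mean-field system and $\eps:=\sup|a'-a|+\sup|b'-b|$ is small enough, then $(a',b')$ is regular and lies within distance $C\eps$ of $(a,b)$. Neither the smallness required nor $C$ depends on the derivatives of $a',b'$.
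\end{lemma}

\begin{proof}
Let $\Vb$ and $V$ solve $(a,b)$ and $(a',b')$. Then $r=V-\Vb$ solves the equation of Lemma~\ref{lem:stab1}, with right-hand side equal to the curl of
\[
\big[a(V)-a(\Vb)+(a'-a)(V)\big](\nabla r+\nabla\Vb)+b(V)-b(\Vb)+(b'-b)(V)+F(V)-F(\Vb).
\]
If $|r|\le\eps_0$, the $L^p$-norm of this field is at most $(C\eps_0+\eps)\norm{\nabla r}{p}+C\norm{r}{p}+C\eps$. For small $\eps_0$ and $\eps$, Lemma~\ref{lem:stab1} gives \eqref{equ:bootstrap}.
\end{proof}

The other two stages create fluctuations with unbounded gradients, so they require weaker norms. They concern only systems $(a_0,\alpha)$, whose nonlinearity is in conservation form. For $w=(w_\omega,w_B)$ let
\begin{align*}
\mathcal Aw&:=-D\Delta w-\curl\big(a_0(\Vb)\nabla w+a_0(w)\nabla\Vb+\alpha w+F'(\Vb)w\big),\\
\mathcal N(w)&:=\curl\big[\big(\divg(w_B\otimes w_B),-\eta\divg(w_B\otimes w_B)\big)+F(w)\big].
\end{align*}
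If $w$ is solenoidal, the right-hand sides of $(a_0,\alpha)$ at $\Vb+w$ and at $\Vb$ differ by $-\mathcal Aw+\mathcal N(w)$. By Lemma~\ref{lem:products}(i),
\begin{equation}\label{equ:tame}
\norm{\mathcal N(w)}{s-2,p}\le C\norm{w}{\infty}\norm{w}{s,p},\qquad0<s<1.
\end{equation}

\begin{lemma}\label{lem:stab2}
For $s\in[\frac14,1)$ there is $c_0>0$ with the following property. Let $r\in\mathbb X^s_t$ satisfy $r(0)=0$ and $\partial_tr+\mathcal Ar=h_1+h_2$. Suppose that, at each time,
\[
\norm{h_1}{s-2,p}\le c_0\norm{r}{s,p}+C_1\norm{r}{s-1/2,p}+y,\qquad\norm{h_2}{s-3/2,p}\le C_1\norm{r}{s,p},
\]
where $y\in L^p(0,t)$. Then $\norm{r}{\mathbb X^s_t}+\norm{r}{\mathcal C_t}\le C\norm{y}{L^p(0,t)}$. The constant $C$ may depend on $C_1$, but $c_0$ does not.
\end{lemma}

\begin{proof}
Split $r$ into the solutions with forcing $h_1$ and $h_2$, and apply Lemma~\ref{lem:linear}(ii) at the levels $s$ and $s+\frac12$, respectively. In the notation of that lemma, interpolation gives
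\[
\wn{r}{s}+\lambda^{1/4}\wn{r}{s-1/2}\le C_2\big(\wn{h_1}{s-2}+\lambda^{-1/4}\wn{h_2}{s-3/2}\big)
\]
for all large $\lambda$. Take $c_0=1/(4C_2)$ and $\lambda^{1/4}\ge4C_1C_2$. The terms containing $r$ are then absorbed. The equation bounds $\partial_tr$, and Lemma~\ref{lem:embedding} bounds the H\"older norm.
\end{proof}

\subsection{Eddy diffusion from a non-symmetric $\alpha$-effect}

Let $\theta:\R\to[0,1]$ be smooth and periodic, and let $\langle\cdot\rangle$ denote the average over a period. For a matrix $A$ whose eigenvalues have positive real part, set
\[
Q(A):=\Big\langle\theta(\cdot)\int_0^\infty\mathrm e^{-s'A}\,\theta(\cdot-s')\,\dd s'\Big\rangle.
\]
This matrix depends smoothly on $A$. Let $e,f$ be two distinct vectors of the standard basis, let $\delta>0$, and write $x_e=e\cdot x$. Given $a$, define $a^\sharp$ by
\begin{equation}\label{equ:sharp}
a^\sharp(t,V)\nabla V':=a(t,V)\nabla V'-\tfrac12\delta^2\zeta(t)^2\,\Big[f\cdot Q\big(A(a(t,V);e)\big)(e\times\nabla V'_f)\Big]e.
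\end{equation}
For $M\in\mathbb N$, let
\[
\phi_M:=\delta\,\zeta(t)\,\theta(M^2t)\cos(Mx_e),\qquad\alpha_MV:=-V_f\nabla\phi_M.
\]
The field $\alpha_M$ has size $M$. Nevertheless,
\begin{equation}\label{equ:null}
\curl(\alpha_MV)=\nabla\phi_M\times\nabla V_f=\curl(\phi_M\nabla V_f),
\end{equation}
so it acts as a perturbation of size $\delta$ of the principal part.

\begin{proposition}\label{prop:step}
Let $\delta\le1/(8C_0)$. Suppose that $(a,b)$ and $(a^\sharp,b)$ are mean-field systems and that the latter is regular. Then $(a,b+\alpha_MV)$ approximates $(a^\sharp,b)$ as $M\to\infty$.
\end{proposition}

\begin{proof}
Let $\Vb$ solve $(a^\sharp,b)$, and put $A_e(t,x):=A(a(t,\Vb);e)$. All constants below are independent of $M$ and of the datum.

\emph{Step 1: Correctors.} Let $z(t,x,s)$ and $H(t,x,s)$ be the solutions, periodic in $s$, of
\begin{equation}\label{equ:cell}
\partial_sz+A_ez=-\theta(s)\,e\times\nabla\Vb_f,\qquad
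\partial_sH=\tfrac12\delta^2\zeta^2\curl\big((\theta z_f-\langle\theta z_f\rangle)e\big),\quad H|_{s=0}=0.
\end{equation}
They are smooth, with bounded derivatives. Since $\langle\theta z\rangle=-Q(A_e)(e\times\nabla\Vb_f)$, we have
\begin{equation}\label{equ:gain}
(a^\sharp-a)(\Vb)\nabla\Vb=\tfrac12\delta^2\zeta^2\langle\theta z_f\rangle e.
\end{equation}
Evaluating $z$ and $H$ at $s=M^2t$, define
\[
Z:=M^{-1}\delta\zeta\,z\sin(Mx_e),\qquad\Va:=\Vb+Z+M^{-2}H.
\]
Then $\Va(0)=\Vb(0)$, and
\begin{equation}\label{equ:Vapp}
|\Va-\Vb|\le CM^{-1},\qquad|\nabla\Va|\le C,\qquad\norm{\Va-\Vb}{\mathcal C_T}\le CM^{2\vartheta-1}.
\end{equation}

\emph{Step 2: The residual.} Let
\[
\varrho:=\partial_t\Va-D\Delta\Va-\curl\big(a(\Va)\nabla\Va+b(\Va)+F(\Va)+\phi_M\nabla\Va_f\big).
\]
Write $\equiv$ for equality up to $O(M^{-1})$ in $L^\infty(0,T;H^{-1,p})$. By Lemma~\ref{lem:products}(iii), we have $c\,\mathrm e^{\ii jMx_e}\equiv0$ whenever $j\neq0$ is a fixed integer and $c$ is bounded in $L^\infty(0,T;C^2)$. The equation for $\Vb$ and \eqref{equ:Vapp} give
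\begin{align*}
\varrho&\equiv\curl\big((a^\sharp-a)(\Vb)\nabla\Vb\big)+\big[\partial_sH-\curl(\phi_M\nabla Z_f)\big]\\
&\quad+\big[\partial_tZ-D\Delta Z-\curl(a(\Vb)\nabla Z)-\curl(\phi_M\nabla\Vb_f)\big].
\end{align*}
In the last bracket, the terms of order $M$ add up to
\[
M\delta\zeta\big(\partial_sz+A_ez+\theta\,e\times\nabla\Vb_f\big)\sin(Mx_e)=0.
\]
The other terms in it have the form $c\,\mathrm e^{\pm\ii Mx_e}$, so this bracket is $\equiv0$. Next,
\[
\phi_M\nabla Z_f=\tfrac12\delta^2\zeta^2\theta z_f\,\big(1+\cos(2Mx_e)\big)\,e+O(M^{-1})\quad\text{in }L^\infty.
\]
For scalar $c$ we have $\curl(c\cos(2Mx_e)e)=\cos(2Mx_e)\nabla c\times e\equiv0$, because $e\times e=0$. By \eqref{equ:cell}, the first bracket is thus $\equiv-\frac12\delta^2\zeta^2\curl(\langle\theta z_f\rangle e)$. In view of \eqref{equ:gain}, we obtain $\varrho\equiv0$.

\emph{Step 3: Conclusion.} Let $V$ solve $(a,b+\alpha_MV)$, and let $r:=V-\Va$. By \eqref{equ:null},
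\[
\partial_tr-D\Delta r-\curl(a(\Vb)\nabla r)=\curl X-\varrho,
\]
where
\[
X=\phi_M\nabla r_f+[a(V)-a(\Vb)]\nabla r+[a(V)-a(\Va)]\nabla\Va+b(V)-b(\Va)+F(V)-F(\Va).
\]
If $|V-\Vb|\le\eps_0$, then $\norm{X}{p}\le(\delta+C\eps_0)\norm{\nabla r}{p}+C\norm{r}{p}$. Choose $\eps_0$ with $C\eps_0\le1/(8C_0)$. Lemma~\ref{lem:stab1} gives $\norm{r}{\mathcal C_t}\le CM^{-1}$, and \eqref{equ:bootstrap} follows from \eqref{equ:Vapp}.
\end{proof}

The condition on $\delta$ does not involve $b$ or the derivatives of $a$. This allows us to iterate.

\begin{proposition}\label{prop:iterate}
For every $\eps>0$ there is a matrix field $\alpha\in C_c^\infty(I\times\T)$ such that $(a_0,\alpha)$ is regular and lies within distance $\eps$ of the $K$-system.
\end{proposition}

\begin{proof}
Let $\eps_1>0$ be small; it will be fixed in Step~3.

\emph{Step 1: Choice of the pulse.} The symbols $A=A(a;e_j)$, $a\in\mathfrak A$, form a compact set of matrices whose spectra lie in $\{\re z\ge m/2\}$. Hence $|\mathrm e^{-sA}|\le C\mathrm e^{-ms/4}$ and $|\mathrm e^{-sA}-\mathrm{Id}|\le Cs$ for $s\ge0$, uniformly on this set. Take $\theta\not\equiv0$ of period $P\ge2$, supported modulo $P$ in $(0,\ell)$, where $\ell\le1$. Separating the current pulse from the earlier ones, we find
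\[
Q(A)=q_0\big(\mathrm{Id}+O(\ell)+O(\mathrm e^{-mP/4})\big),\qquad q_0:=\frac1{2P}\Big(\int_0^P\theta\,\dd s\Big)^2.
\]
Fix $\ell$, $P$ and $\theta$ so that $|Q(A)/q_0-\mathrm{Id}|\le\eps_1$ for all these $A$.

\emph{Step 2: The intermediate systems.} For $n\in\mathbb N$, define $\delta$ by $\frac12\delta^2q_0=K_0/n$. Take $n$ so large that $\delta\le1/(8C_0)$ and $12K_0/n\le\eps_*$, and assume that $12K_0\eps_1\le\eps_*$. Starting from $a_0$, define $a_{j+1}:=a_j^\sharp$ for $0\le j<6n$, with $(e,f)$ running cyclically through the six possible ordered pairs. As long as $a_j$ takes values in $\mathfrak A$, formula \eqref{equ:sharp} gives
\[
\Big|(a_{j+1}-a_j)\nabla V'-\frac{K(t)}n\big((e\times f)\cdot\nabla V'_f\big)e\Big|\le\frac{K_0\eps_1}n|\nabla V'|.
\]
For $e=e_3$, the two choices of $f$ contribute $(\partial_2V_1'-\partial_1V_2')e_3$. Thus
\[
\sum_{(e,f)}\big((e\times f)\cdot\nabla V'_f\big)e=-\curl V'.
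\]
By induction, $a_j$ lies within $6K_0(\eps_1+1/n)\le\eps_*$ of $a_0-\lfloor j/6\rfloor n^{-1}K\curl$. Hence every $a_j$ takes values in $\mathfrak A$. Moreover, $\sup|a_{6n}-\bar a|\le6K_0\eps_1$.

\emph{Step 3: Descent.} By Lemma~\ref{lem:uniform}, we can fix $\eps_1$, independently of $\theta$ and $n$, so that $(a_{6n},0)$ is regular and lies within $\eps/2$ of $(\bar a,0)$. Put $\alpha^{(6n)}=0$. If $(a_{j+1},\alpha^{(j+1)})$ is regular, Proposition~\ref{prop:step} provides $M$ such that, with $\alpha^{(j)}:=\alpha^{(j+1)}+\alpha_M$, the system $(a_j,\alpha^{(j)})$ is regular and lies within $\eps/(12n)$ of it. The field $\alpha=\alpha^{(0)}$ has the required properties.
\end{proof}

\subsection{Reduction to a symmetric $\alpha$-effect}

The noise will produce only symmetric matrices, so we next remove the antisymmetric part of $\alpha$. Every $c\in C_c^\infty(I\times\T)$ can be written as
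\begin{equation}\label{equ:squares}
c=\rho_+^2-\rho_-^2,\qquad\rho_\pm:=\tfrac12(\zeta_1\pm c)\in C_c^\infty(I\times\T),
\end{equation}
where $\zeta_1\in C_c^\infty(I)$ equals $1$ on the temporal support of $c$.

\begin{proposition}\label{prop:symmetric}
Let $(a_0,\alpha)$ be regular and let $\eps>0$. Then there is a symmetric matrix field $\alpha'\in C_c^\infty(I\times\T)$ such that $(a_0,\alpha')$ is regular and lies within distance $\eps$ of $(a_0,\alpha)$.
\end{proposition}

\begin{proof}
By \eqref{equ:squares}, the antisymmetric part of $\alpha$ is a sum of six maps $V\mapsto\rho^2\,l\times V$, with $l\in\{\pm e_1,\pm e_2,\pm e_3\}$ and $\rho\in C_c^\infty(I\times\T)$. We replace them one at a time by multiples of the identity. Changing notation, it suffices to approximate a regular system $(a_0,\alpha V+\rho^2\,l\times V)$ by systems $(a_0,\alpha+\alpha_L)$ with scalar $\alpha_L$.

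\emph{Step 1: An intermediate system.} For $\Gamma>0$ and $A_l(V):=A(a_0(V);l)$, let
\[
b_\Gamma(t,x,V):=\rho^2\,\Gamma^2\big(\Gamma^2+A_l(V)^2\big)^{-1}(l\times V).
\]
As $\Gamma\to\infty$, this converges to $\rho^2\,l\times V$ uniformly for $V\in\mathcal O$. By Lemma~\ref{lem:uniform}, it suffices to approximate the regular system $(a_0,\alpha V+b_\Gamma)$ for a fixed large $\Gamma$. Let $\Vb$ denote its solution. Constants may now depend on $\Gamma$.

\emph{Step 2: The travelling wave.} For $L\in\mathbb N$ put $\Theta:=L\,l\cdot x+\Gamma L^2t$ and
\[
\alpha_L:=(2\Gamma L)^{1/2}\rho\cos\Theta,\qquad
Z:=(2\Gamma/L)^{1/2}\rho\re(z\,\mathrm e^{\ii\Theta}),\qquad
z:=\ii\big(\ii\Gamma+A_l(\Vb)\big)^{-1}(l\times\Vb).
\]
Then $Z(0)=0$, and
\begin{equation}\label{equ:Zbounds}
\norm{Z}{\infty}\le CL^{-1/2},\qquad\norm{Z}{1/2,p}\le C,\qquad\norm{Z}{\mathcal C_T}\le CL^{2\vartheta-1/2}.
\end{equation}
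In $\partial_tZ+\mathcal AZ-\curl(\alpha_L\Vb)$, the terms of order $L^{3/2}$ cancel, by the choice of $z$. The nonlocal term $\curl(\mathcal KZ_\omega\times\Vb)$ is $O(L^{-1/2})$ in $H^{-1,p}$. All other terms have the form $L^{1/2}c\,\mathrm e^{\pm\ii\Theta}$, with $c$ bounded in $C^2(\T)$. Furthermore, $\re z=\Gamma(\Gamma^2+A_l^2)^{-1}(l\times\Vb)$, so that
\[
\alpha_LZ=b_\Gamma(\Vb)+\Gamma\rho^2\re(z\,\mathrm e^{2\ii\Theta}).
\]
By Lemma~\ref{lem:products}(iii), the residual $\varrho:=\partial_tZ+\mathcal AZ-\curl(\alpha_L\Vb+\alpha_LZ-b_\Gamma(\Vb))$ therefore satisfies
\begin{equation}\label{equ:resL}
\norm{\varrho}{-3/2,p}\le CL^{-1/2}.
\end{equation}

\emph{Step 3: Conclusion.} Let $V$ solve $(a_0,\alpha+\alpha_L)$, and put $w:=V-\Vb$ and $r:=w-Z$. The field $w$ is solenoidal, so
\[
\partial_tr+\mathcal Ar=\mathcal N(w)+\curl(\alpha_Lr)-\varrho.
\]
Lemma~\ref{lem:products}(iv), applied to $\rho r$, gives $\curl(\alpha_Lr)=h+h_2$, where
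\[
\norm{h}{-3/2,p}\le C\norm{r}{p},\qquad\norm{h_2}{-1,p}\le C\norm{r}{1/2,p}.
\]
If $|w|\le\eps_0$, then \eqref{equ:tame} and \eqref{equ:Zbounds} yield
\[
\norm{\mathcal N(w)}{-3/2,p}\le C\norm{w}{\infty}\big(\norm{r}{1/2,p}+1\big)\le C\eps_0\norm{r}{1/2,p}+C\norm{r}{\infty}+CL^{-1/2}.
\]
Since $H^{1/4,p}\subset L^\infty$, we have $\norm{r}{\infty}\le\eps_0\norm{r}{1/2,p}+C_{\eps_0}\norm{r}{p}$. In view of \eqref{equ:resL}, for small $\eps_0$ Lemma~\ref{lem:stab2} applies with $s=\frac12$, $h_1=\mathcal N(w)+h-\varrho$ and $y=CL^{-1/2}$. Thus $\norm{r}{\mathcal C_t}\le CL^{-1/2}$, and \eqref{equ:bootstrap} follows from \eqref{equ:Zbounds}.
\end{proof}

\section{Convergence and global regularity}\label{sec:conv}

\subsection{Convergence to a mean-field system}

We first give a criterion for a small noise to act as a prescribed $\alpha$-effect.

\begin{proposition}\label{prop:noise}
Let $\frac14\le s<\gamma<1$ and let $\alpha$ be a smooth matrix field. Let $\Vb$ range over a family of solenoidal solutions of $(a_0,\alpha)$, with $\bar\omega$ of zero mean, that is bounded in $C^\infty([0,T]\times\T)$. Let $\chi^N$ be noises and $o_N\to0$ numbers such that $|\chi^N|_\gamma\le o_N$ and
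\begin{equation}\label{equ:criterion}
\norm{\mathcal R_Nv}{s-2,p}\le o_N(1+\norm{v}{s,p}),\qquad\mathcal R_Nv:=\curl\Big(\frac12\sum_i\chi_i^N\times G_i^Nv-\alpha v\Big),
\end{equation}
for all smooth $v$ and all $t\le T$. Then, for every $\eps>0$, the maximal strong solution $(V,\tau)$ with noise $\chi^N$ and datum $\Vb(0)$ satisfies
\[
\inf_{\Vb}\mathbb P\big(\tau>T,\ \norm{V-\Vb}{\mathcal C_T}\le\eps\big)\to1\qquad\text{as }N\to\infty.
\]
\end{proposition}

\begin{proof}
The difference $w=V-\Vb$ is solenoidal, and by \eqref{equ:ito},
\[
\dd w+\mathcal Aw\,\dd t=\big(\mathcal N(w)+\mathcal R_NV\big)\dd t+\sum_iG_i^NV\,\dd\beta_i,\qquad w(0)=0.
\]
Choose $\eps_0\in(0,1)$ so that $C\eps_0\le c_0$, with $C$ from \eqref{equ:tame} and $c_0$ from Lemma~\ref{lem:stab2}. Define
\[
t_*:=T\wedge\tau\wedge\inf\Big\{t<\tau:\ \norm{w(t)}{\infty}\ge\eps_0\ \text{ or }\ \norm{w}{L^p(0,t;H^{s,p})}\ge1\Big\}
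\]
and
\[
Y(t):=\sum_i\int_0^t\mathrm e^{(t-t')D\Delta}\,\mathbf 1_{\{t'<t_*\}}\,G_i^NV(t')\,\dd\beta_i(t').
\]
Lemma~\ref{lem:products}(ii) gives $\sum_i\norm{G_i^NV}{s-1,p}^2\le Co_N^2(1+\norm{w}{s,p})^2$. Hence, by Lemma~\ref{lem:smr},
\begin{equation}\label{equ:Ysmall}
\mathbb E\,\Xi^p\le Co_N^p,\qquad\Xi:=\norm{Y}{L^p(0,T;H^{s,p})}+\norm{Y}{\mathcal C_T}.
\end{equation}

On $[0,t_*)$, the field $r:=w-Y$ solves, path by path,
\[
\partial_tr+\mathcal Ar=\mathcal N(w)+\mathcal R_NV-(\mathcal A+D\Delta)Y.
\]
The $H^{s-2,p}$-norm of the right-hand side is at most
\[
c_0\norm{r}{s,p}+C\norm{Y}{s,p}+Co_N(1+\norm{w}{s,p}).
\]
Lemma~\ref{lem:stab2} and the definition of $t_*$ now give
\[
\norm{w}{L^p(0,t;H^{s,p})}+\norm{w}{\mathcal C_t}\le C(\Xi+o_N)\qquad\text{for all }t<t_*,
\]
with a deterministic constant $C$. By Proposition~\ref{prop:local}, it follows that $t_*<\tau$. On the event $\{C(\Xi+o_N)<\min\{\eps,\eps_0\}\}$, neither threshold in the definition of $t_*$ is reached. On this event, therefore, $t_*=T<\tau$ and $\norm{w}{\mathcal C_T}\le\eps$. By \eqref{equ:Ysmall}, its probability tends to one, uniformly in $\Vb$.
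\end{proof}

\subsection{Construction of the noise}

\begin{lemma}\label{lem:helical}
Let $\alpha\in C_c^\infty(I\times\T)$ be symmetric. There are noises $\chi^N=(\chi^N_1,\dots,\chi^N_{24})$, supported in $I\times\T$, such that $|\chi^N|_\gamma\le CN^{\gamma-1/2}$ for $0<\gamma<1$, and such that \eqref{equ:criterion} holds for $s=\frac14$ with $C/N$ in place of $o_N$.
\end{lemma}

\begin{proof}
The six matrices $k\otimes k$, with $k=e_i$ or $k=e_i+e_j$, $i<j$, form a basis of the symmetric matrices. By \eqref{equ:squares}, $\alpha$ is a sum of twelve terms $\pm\rho^2\,k\otimes k/|k|$ with $\rho\in C_c^\infty(I\times\T)$. We produce each of them with two fields.

Choose orthonormal vectors $v_1,v_2\perp k$ with $v_1\times v_2=\mp k/|k|$. Put $c:=v_1+\ii v_2$ and $c':=\ii k\times c/|k|^2$, so that $\ii k\times c'=c$. The two fields are the real and imaginary parts of the solenoidal field
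\[
X:=N^{-3/2}\curl\big(\rho\,c'\,\mathrm e^{\ii Nk\cdot x}\big)=N^{-1/2}U\mathrm e^{\ii Nk\cdot x},\qquad U:=\rho c+N^{-1}\nabla\rho\times c'.
\]
The bound on $|\chi^N|_\gamma$ is immediate. For real $v$, the contribution of these two fields to $\sum_i\chi_i\times\curl(\chi_i\times v)$ is
\[
\re\big[\bar X\times\curl(X\times v)\big]=\re\big[\bar U\times\big(\ii k\times(U\times v)\big)\big]+N^{-1}\re\big[\bar U\times\curl(U\times v)\big].
\]
No oscillating factor remains. Since $k\times(c\times v)=(k\cdot v)c$ and $\ii\,\bar c\times c=-2v_1\times v_2$, this expression equals
\[
\pm2\rho^2(k\cdot v)\,k/|k|+N^{-1}\mathcal M_Nv,
\]
where $\mathcal M_N$ is a first-order differential operator with coefficients bounded in $C^\infty$, uniformly in $N$. The contribution of the two fields to $\sum_i\chi_i\times\curl\chi_i$ is
\[
\re\big[\bar U\times(\ii k\times U)\big]+N^{-1}\re\big[\bar U\times\curl U\big].
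\]
This is $O(N^{-1})$ in $C^\infty$, because $\bar c\times(\ii k\times c)=2\ii k$ is purely imaginary. Summing over the twelve terms and taking the curl proves the claim.
\end{proof}

\subsection{Global smooth solutions}

We can now state and prove the main results. Each of them holds for \eqref{equ:shmhd}, for every $\mu\in\R$, and also for stochastic electron MHD.

\begin{theorem}[Eddy diffusion of arbitrary size]\label{the:eddy}
Let $I$ be an open interval with closure in $(0,T)$, and let $K=\zeta_0^2$ with $\zeta_0\in C_c^\infty(I)$. Let $\mathcal V$ be a family of solutions of the $K$-system that is bounded in $C^\infty([0,T]\times\T)$. For every $\gamma\in(0,\frac12)$ and $\eps>0$, there is a noise $\chi=(\chi_1,\dots,\chi_{24})$, supported in $I\times\T$ and with $|\chi|_\gamma\le\eps$, that has the following property. For every $\Vb\in\mathcal V$, the maximal strong solution with datum $\Vb(0)$ satisfies
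\[
\mathbb P\big(\tau>T,\ \norm{V-\Vb}{C^\vartheta([0,T]\times\T)}\le\eps\big)\ge1-\eps.
\]
\end{theorem}

\begin{proof}
Write $K=K_0\zeta^2$ with $|\zeta|\le1$, as in Section~\ref{subsec:setup}. By Propositions~\ref{prop:iterate} and~\ref{prop:symmetric}, there is a symmetric $\alpha\in C_c^\infty(I\times\T)$ such that $(a_0,\alpha)$ is regular and lies within $\eps/2$ of the $K$-system. The noises of Lemma~\ref{lem:helical} satisfy the hypotheses of Proposition~\ref{prop:noise}, with $s=\frac14$ and H\"older exponent $\frac38$. It remains to take $N$ large.
\end{proof}

The restriction on $\gamma$ cannot be relaxed beyond $\frac12$.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $\gamma\in(\frac12,1)$, and let $\chi^N$ be any noises with $|\chi^N|_\gamma\to0$. Let $\Vb$ be a smooth solution on $[0,T]$ of the deterministic Hall--MHD system, with no additional diffusion. Then the strong solutions with datum $\Vb(0)$ satisfy $\mathbb P(\tau>T,\ \norm{V-\Vb}{\mathcal C_T}\le\eps)\to1$ for every $\eps>0$.
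\end{proposition}

\begin{proof}
Take $s=\frac12$ and $\alpha=0$. By Lemma~\ref{lem:products}(ii), multiplication by $\chi_i^N$ is bounded on both $H^{1/2,p}$ and $H^{-1/2,p}$, with norm at most $C\norm{\chi_i^N}{C^\gamma}$. Hence $\norm{\mathcal R_Nv}{-3/2,p}\le C|\chi^N|_\gamma^2(1+\norm{v}{1/2,p})$, and Proposition~\ref{prop:noise} applies.
\end{proof}

\begin{theorem}[Global regularity]\label{the:global}
Let $\nu,\sigma,\eta>0$. For all $R,T_0,\eps>0$ and $\gamma\in(0,\frac12)$, there is a noise $\chi=(\chi_1,\dots,\chi_{24})$, supported in $(0,T_0)\times\T$ and with $|\chi|_\gamma\le\eps$, that has the following property. For every admissible datum with $\norm{u_0}{H^3}^2+\norm{B_0}{H^3}^2\le R^2$, with probability at least $1-\eps$, the unique maximal strong solution of \eqref{equ:shmhd} is global, is smooth in space for $t>0$, and satisfies
\[
\norm{u(t)}{H^3}^2+\norm{B(t)-B^\flat}{H^3}^2\le\eps\,\mathrm e^{-m(t-T_0)/2},\qquad t\ge T_0.
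\]
\end{theorem}

\begin{proof}
\emph{Step 1: Energy estimate for the $K$-system.} Let
\[
\mathcal E:=\norm{u}{H^3}^2+\norm{B-B^\flat}{H^3}^2,\qquad\mathcal D:=\norm{\nabla u}{H^3}^2+\norm{\nabla B}{H^3}^2\ge\mathcal E.
\]
We differentiate the equations for $u$ and $B$ up to three times and take inner products. The terms containing $B^\flat$ form a skew-symmetric operator with constant coefficients, so they drop out. For the Hall term we use $(\partial^jJ\times B)\cdot\partial^jJ=0$ and the usual commutator estimate, as in~\cite{ChaDegLiu14}. For the other nonlinear terms we use that $H^3$ is an algebra. This gives $\frac12\mathcal E'+(m+K)\mathcal D\le C\mathcal E\mathcal D^{1/2}$, and thus
\begin{equation}\label{equ:energy}
\mathcal E'+(m+2K)\mathcal E\le C_*\mathcal E^2,
\end{equation}
with $C_*$ independent of $K$. We draw two conclusions. First, for $T_*:=\min\{T_0,1/(2C_*R^2)\}$, the solution exists on $[0,T_*]$, and
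\[
\mathcal E(t)\le2R^2\exp\Big(-2\int_0^tK\,\dd t'\Big).
\]
Second, if $\mathcal E(t_1)\le\eps_2:=\min\{\eps,m/(2C_*)\}$, then the solution is global, and $\mathcal E(t)\le\eps_2\mathrm e^{-m(t-t_1)/2}$ for $t\ge t_1$.

\emph{Step 2: Choice of $K$.} Let $I:=(T_*/3,2T_*/3)$. Choose $K=\zeta_0^2$, with $\zeta_0\in C_c^\infty(I)$, so that $2R^2\exp(-2\int K)\le\eps_2/4$. The solutions $\Vb$ of the $K$-system with data in the given ball are bounded in $L^\infty(0,T_*;H^2)\cap W^{1,\infty}(0,T_*;L^2)$, hence in a H\"older space. By Lemma~\ref{lem:quasilinear}, they are bounded in $C^\infty([T_*/4,T_*]\times\T)$.

\emph{Step 3: Conclusion.} Let the noise be supported in $I\times\T$, so that $V=\Vb$ on $[0,T_*/4]$. For $\eps'\in(0,1]$ consider the event
\[
\mathcal G:=\big\{\tau>T_*,\ \norm{V-\Vb}{C^\vartheta([T_*/4,T_*]\times\T)}\le\eps'\big\}.
\]
On $[2T_*/3,T_*]$ the field $V$ solves the deterministic system. On $\mathcal G$, Lemma~\ref{lem:quasilinear} therefore bounds $V(T_*)$ in $H^6$, by a constant that depends neither on the noise nor on $\eps'$. Interpolation gives $\norm{V(T_*)-\Vb(T_*)}{H^3}\le C\sqrt{\eps'}$. Fix $\eps'$ so small that this implies $\mathcal E(T_*)\le\eps_2$ for $V$. By Step~1, applied with $K=0$ after time $T_*$, the assertions of the theorem hold on $\mathcal G$. Finally, Theorem~\ref{the:eddy}, applied on $[T_*/4,T_*]$ with tolerance $\min\{\eps,\eps'/2\}$, provides a noise for which $\mathbb P(\mathcal G)\ge1-\eps$ for every datum in the ball.
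\end{proof}

If the coefficients may react to the solution at finitely many times, the exceptional event can be removed.

\begin{corollary}\label{cor:as}
Let $T_0,\eps>0$ and $\gamma\in(0,\frac12)$. For every admissible datum there are progressively measurable, spatially smooth, solenoidal fields $\chi_1,\dots,\chi_{24}$ for which \eqref{equ:ito} almost surely has a global strong solution. They vanish for $t\ge T_0$, and they satisfy $\sum_i\norm{\chi_i(t)}{C^\gamma}^2\le\eps^2$ for all $t$. Between consecutive members of an almost surely finite sequence of stopping times, they are time translates of noises given by Theorem~\ref{the:global}.
\end{corollary}

\begin{proof}
We make successive attempts. Attempt $k\ge1$ starts from the current state and uses the noise of Theorem~\ref{the:global} with time $2^{-k}T_0$, with tolerance $\min\{\eps,\frac12\}$, and with $R$ equal to the least integer exceeding the current $H^3$-norm. In the notation of the preceding proof, we abandon the attempt at the first time $t\le T_*$ at which $\norm{V-\Vb}{C^\vartheta([T_*/4,t]\times\T)}$ reaches $\eps'$. By Proposition~\ref{prop:local}, the solution cannot blow up at or before this time, so the next attempt starts from a smooth state. If an attempt is not abandoned, the solution is global. By the strong Markov property of the Brownian motions, each attempt succeeds with conditional probability at least $\frac12$. Hence almost surely one of them succeeds.
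\end{proof}

\appendix

\section{Auxiliary inequalities}

\begin{lemma}\label{lem:products}
The following estimates hold on $\T$. In (iii) and (iv), $l\in\mathbb Z^3\setminus\{0\}$ is fixed, and the constants are independent of $L\in\mathbb N$.
\begin{enumerate}
\item[(i)] $\norm{vw}{s,p}\le C(\norm{v}{\infty}\norm{w}{s,p}+\norm{w}{\infty}\norm{v}{s,p})$ for $s>0$.
\item[(ii)] $\norm{vw}{s,p}\le C\norm{v}{C^\gamma}\norm{w}{s,p}$ for $|s|<\gamma<1$.
\item[(iii)] $\norm{c\,\mathrm e^{\ii Ll\cdot x}}{s,p}\le CL^s\norm{c}{C^2}$ for $|s|\le2$.
\item[(iv)] $L^{1/2}\mathrm e^{\ii Ll\cdot x}v=v_1+v_2$, with $\norm{v_1}{-1/2,p}\le C\norm{v}{p}$ and $\norm{v_2}{p}\le C\norm{v}{1/2,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), see~\cite[Chapter~4]{RunSic96}. Estimate (iii) is clear for $s=2$, follows from two integrations by parts for $s=-2$, and extends by interpolation. For (iv), let $S$ be a smooth Fourier cut-off that is supported in $|k|\le L/2$ and equals $1$ for $|k|\le L/4$. Take $v_1=L^{1/2}\mathrm e^{\ii Ll\cdot x}Sv$ and $v_2=L^{1/2}\mathrm e^{\ii Ll\cdot x}(1-S)v$. The spectra of $v_1$ and $(1-S)v$ lie in $|k|\ge L/4$, so both bounds follow from Bernstein's inequality.
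\end{proof}

\begin{lemma}\label{lem:embedding}
Let $s\ge\frac14$ and $t\le T$. If $r\in\mathbb X^s_t$ and $r(0)=0$, then $\norm{r}{\mathcal C_t}\le C\norm{r}{\mathbb X^s_t}$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Extend $r$ by reflection across $t$ and then by zero. The mixed derivative theorem gives $\mathbb X^s_T\subset H^{1/16,p}(0,T;H^{s-1/8,p})$. For $p=40$, Sobolev's inequality embeds the latter space into $C^{3/80}([0,T];C^{1/20})\subset\mathcal C_T$.
\end{proof}

\begin{lemma}[Stochastic maximal regularity]\label{lem:smr}
Let $s\ge\frac14$, let $g_i$ be progressively measurable fields of zero mean, and let $Y(t)=\sum_i\int_0^t\mathrm e^{(t-t')D\Delta}g_i\,\dd\beta_i$. Then
\[
\mathbb E\norm{Y}{L^p(0,T;H^{s,p})}^p+\mathbb E\norm{Y}{\mathcal C_T}^p\le C\,\mathbb E\int_0^T\Big(\sum_i\norm{g_i}{s-1,p}^2\Big)^{p/2}\dd t.
\]
\end{lemma}

\begin{proof}
Apply~\cite[Theorems~1.1 and~1.2]{NeeVerWei12} to $-D\Delta$ on fields of zero mean, with integrand $(-\Delta)^{(s-1)/2}g_i$. They bound $\mathbb E\norm{Y}{H^{\kappa,p}(0,T;H^{s-2\kappa,p})}^p$ by the right-hand side, for each $\kappa\in[0,\frac12)$. Take $\kappa=0$ and $\kappa=\frac1{16}$, and use the embedding in the preceding proof.
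\end{proof}

\section{Parabolic systems}

The results below are standard. We include the arguments because the independence of $C_0$ from the modulus of continuity is essential in Proposition~\ref{prop:iterate}.

\begin{lemma}\label{lem:linear}
Let $1<q<\infty$ and $\Lambda\ge1$. Let $A^{jk}$ be continuous matrix fields on $[0,T]\times\T$ with $|A^{jk}|\le\Lambda$, and suppose that the eigenvalues of $\xi_j\xi_kA^{jk}$ have real part at least $|\xi|^2/\Lambda$. Put $\mathcal Pv:=\partial_tv-\partial_j(A^{jk}\partial_kv)$. For $t\le T$ and $\lambda>0$, let $\wn{v}{s}$ be the norm of $t'\mapsto\mathrm e^{-\lambda t'}v(t')$ in $L^q(0,t;H^{s,q})$.
\begin{enumerate}
\item[(i)] For $g_0,g_1\in L^q((0,t)\times\T)$, the problem $\mathcal Pv=\divg g_1+g_0$, $v(0)=0$, has a unique solution in $L^q(0,t;H^{1,q})$, and
\[
\wn{\nabla v}{0}+\lambda^{1/2}\wn{v}{0}\le C_0\big(\wn{g_1}{0}+\lambda^{-1/2}\wn{g_0}{0}\big),\qquad\lambda\ge\lambda_0.
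\]
Here $C_0$ depends only on $q$ and $\Lambda$, while $\lambda_0\ge1$ depends also on the modulus of continuity of the $A^{jk}$.
\item[(ii)] Suppose that the $A^{jk}$ are smooth, and let $\mathcal B(t)$ be bounded from $H^{s,q}$ to $H^{s-1,q}$ for every $s$, uniformly in $t$. For every $s\in\R$ and $h\in L^q(0,t;H^{s-2,q})$, the problem $\mathcal Pv+\mathcal Bv=h$, $v(0)=0$, has a unique solution in $L^q(0,t;H^{s,q})$. For all large $\lambda$ it satisfies $\wn{v}{s}+\lambda\wn{v}{s-2}\le C\wn{h}{s-2}$.
\end{enumerate}
The constants are independent of $t$, and they are uniform over bounded families of smooth coefficients.
\end{lemma}

\begin{proof}
For constant coefficients, $\mathfrak m:=(\ii\varsigma+\lambda+\xi_j\xi_kA^{jk})^{-1}$ is parabolically homogeneous in $(\varsigma,\lambda,\xi)$, and smooth away from the origin for $\lambda\ge0$. By the Marcinkiewicz theorem and transference, $\xi_j\xi_k\mathfrak m$, $\lambda^{1/2}\xi_j\mathfrak m$ and $\lambda\mathfrak m$ are multipliers on $L^q(\R\times\T)$, with norms depending only on $q$ and $\Lambda$. Since the solution operator is causal, we obtain (i) with a constant $C'=C'(q,\Lambda)$, and also (ii) for $s=2$ and $\mathcal B=0$.

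In general, choose smooth functions $\psi_n\ge0$ on $[0,T]\times\T$ with $\sum_n\psi_n^q=1$, such that the oscillation of the coefficients on the support of each $\psi_n$ is small compared with $1/C'$. Apply the constant-coefficient estimate to $\psi_nv$, absorb the oscillation, and sum the $q$th powers. This gives (i), with a constant depending only on $q$ and $\Lambda$, up to the terms in which a derivative falls on $\psi_n$. These are bounded by
\[
C_\psi\big(\wn{v}{0}+\lambda^{-1/2}\wn{\nabla v}{0}+\lambda^{-1/2}\wn{g_1}{0}\big),
\]
so for large $\lambda$ they at most double the constant. The case $s=2$ of (ii) is proved in the same way. For other $s$, apply $(1-\Delta)^{(s-2)/2}$ to the equation. The commutator, like $\mathcal B$, is of lower order, and it is absorbed for large $\lambda$. Existence follows by the method of continuity, along the segment joining $A^{jk}$ to $\delta_{jk}\mathrm{Id}$.
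\end{proof}

Finally, we consider systems of the form
\begin{equation}\label{equ:general}
\partial_tV=\partial_j\big(A^{jk}(t,x,V)\partial_kV+g^j(t,x,V,\mathcal K_tV)\big)+A^k(t,x,V)\partial_kV+g^0(t,x,V,\mathcal K_tV),
\end{equation}
with $V$ taking values in an open set $\mathcal U\subset\R^6$. The coefficients are smooth in all variables except $t$, and they and their derivatives are continuous in $t$. The eigenvalues of $\xi_j\xi_kA^{jk}$ have positive real part for $\xi\ne0$. The linear operators $\mathcal K_t$ are measurable in $t$, and they are uniformly bounded from $L^6$ to $L^\infty$ and on each $W^{n,q}$, $1<q<\infty$.

\begin{lemma}\label{lem:quasilinear}
For each datum in $W^{1,6}$ with values in $\mathcal U$, the system \eqref{equ:general} has a unique maximal solution in $L^6_{\mathrm{loc}}(W^{1,6})\cap W^{1,6}_{\mathrm{loc}}(W^{-1,6})$. It is continuous, and it is smooth in $x$ after the initial time.

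Suppose that a solution is uniformly continuous on $[t_0,t_1)\times\T$, with values in a compact subset of $\mathcal U$. Then it extends beyond $t_1$, and for each $t_0'>t_0$ all its spatial derivatives are bounded on $[t_0',t_1]\times\T$. The bounds depend only on the system, the times, the compact set and the modulus of continuity. If the system is smooth in $t$, the same holds for time derivatives.
\end{lemma}

\begin{proof}
We use the following theorem; see~\cite{Pru02}. Consider $v'+\mathsf A(t,v)v=\mathsf F(t,v)$ on a densely embedded pair $X_1\subset X_0$, with $v$ in an open subset of the trace space $(X_0,X_1)_{1-1/q,q}$. Suppose that $\mathsf A$ is continuous with values in $\mathcal L(X_1,X_0)$, that $\mathsf F$ is measurable and locally bounded with values in $X_0$, and that both are locally Lipschitz in $v$, uniformly in $t$. If $\mathsf A(0,v_0)$ has maximal $L^q$-regularity, then there is a unique local solution in $L^q(X_1)\cap W^{1,q}(X_0)$, and it is obtained by Picard iteration.

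Take $q=6$, $X_0=W^{-1,6}$ and $X_1=W^{1,6}$. The trace space $W^{2/3,6}$ embeds into $C^{1/6}$, which gives the Lipschitz conditions. Lemma~\ref{lem:linear}(i) gives maximal regularity, the first-order term being absorbed for large $\lambda$. This proves existence and uniqueness.

Now let $V$ be uniformly continuous. It solves a linear system with continuous coefficients and bounded $g^j$, $g^0$. Lemma~\ref{lem:linear}(i), applied after a cut-off in time, bounds $\nabla V$ in $L^q$ for every $q<\infty$ at times away from $t_0$. Suppose that $\nabla V,\dots,\nabla^nV$ are so bounded. Using difference quotients, we see that $\nabla^nV$ solves a linear system with the same principal part. Its forcing terms are polynomials, with bounded coefficients, in the derivatives of $V$ and $\mathcal K_tV$ of order at most $n$. Hence $\nabla^{n+1}V$ is bounded in every $L^q$. By induction and the equation, $V$ and $\partial_tV$ are bounded in $L^q(t_0',t_1;W^{n,q})$ for all $n$ and $q$. Thus $V(t)$ converges in $C^\infty$ as $t\uparrow t_1$, and the solution can be restarted at $t_1$. Time derivatives are bounded by differentiating the equation.
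\end{proof}

\begin{thebibliography}{99}

\bibitem{AchDegFroLiu11} M.~Acheritogaray, P.~Degond, A.~Frouvelle, and J.-G.~Liu. Kinetic formulation and global existence for the Hall-magneto-hydrodynamics system. \emph{Kinet. Relat. Models} 4 (2011), 901--918.

\bibitem{AgrSar05} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7 (2005), 108--152.

\bibitem{Agr26} A.~Agresti. On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140, 2026.

\bibitem{AgrButLuo26} A.~Agresti, F.~Butori, and E.~Luongo. Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations. arXiv:2606.28575, 2026.

\bibitem{ArmVic25} S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11 (2025).

\bibitem{BenLioPap78} A.~Bensoussan, J.-L.~Lions, and G.~Papanicolaou. \emph{Asymptotic Analysis for Periodic Structures}. North-Holland, 1978.

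\bibitem{ButLuo24} F.~Butori and E.~Luongo. Mean-field magnetohydrodynamics models as scaling limits of stochastic induction equations. arXiv:2406.07206, 2024.

\bibitem{ChaDegLiu14} D.~Chae, P.~Degond, and J.-G.~Liu. Well-posedness for Hall-magnetohydrodynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 555--565.

\bibitem{Dai21} M.~Dai. Nonunique weak solutions in Leray--Hopf class for the three-dimensional Hall-MHD system. \emph{SIAM J. Math. Anal.} 53 (2021), 5979--6016.

\bibitem{DanTan22} R.~Danchin and J.~Tan. The global solvability of the Hall-magnetohydrodynamics system in critical Sobolev spaces. \emph{Commun. Contemp. Math.} 24 (2022); arXiv:1912.09194.

\bibitem{FlaLuo21} F.~Flandoli and D.~Luo. High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021), 309--363.

\bibitem{Gal20} L.~Galeati. On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020), 833--868.

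\bibitem{Hol15} D.~D.~Holm. Variational principles for stochastic fluid dynamics. \emph{Proc. R. Soc. A} 471 (2015), 20140963.

\bibitem{HuPenYan25} R.~Hu, Q.~Peng, and X.~Yang. Well-posedness of the relaxed electron MHD equations with random diffusion. Preprint, 2025.

\bibitem{JunShi26} J.~Jung and J.~Shin. Eventual regularity and asymptotic behavior of Leray--Hopf weak solutions for the Hall-MHD system. arXiv:2606.03542, 2026.

\bibitem{Kra76} R.~H.~Kraichnan. Diffusion of weak magnetic fields by isotropic turbulence. \emph{J. Fluid Mech.} 75 (1976), 657--676.

\bibitem{KraRad80} F.~Krause and K.-H.~R\"adler. \emph{Mean-Field Magnetohydrodynamics and Dynamo Theory}. Pergamon, 1980.

\bibitem{Kun90} H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{Luo23} D.~Luo. Regularization by transport noises for 3D MHD equations. \emph{Sci. China Math.} 66 (2023), 1375--1394.

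\bibitem{Mot23} E.~Motyl. Martingale solutions of the stochastic Hall-magnetohydrodynamics equations on $\R^3$. \emph{J. Differential Equations} 362 (2023), 514--575.

\bibitem{NeeVerWei12} J.~van Neerven, M.~Veraar, and L.~Weis. Stochastic maximal $L^p$-regularity. \emph{Ann. Probab.} 40 (2012), 788--812.

\bibitem{Pru02} J.~Pr\"uss. Maximal regularity for evolution equations in $L_p$-spaces. \emph{Conf. Semin. Mat. Univ. Bari} 285 (2002), 1--39.

\bibitem{RunSic96} T.~Runst and W.~Sickel. \emph{Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}. De Gruyter, 1996.

\bibitem{Soe26} A.~L.~Soenjaya. Stochastic resistive Hall--MHD with current fluctuations: martingale weak solutions via a convergent structure-preserving finite element method. arXiv:2608.13407, 2026.

\bibitem{Yam17} K.~Yamazaki. Stochastic Hall-magneto-hydrodynamics system in three and two and a half dimensions. \emph{J. Stat. Phys.} 166 (2017), 368--397.

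\end{thebibliography}

\end{document}
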